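\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title[Positive currents, oscillation, and effective cycles]{The distance from a strongly positive current to effective cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babaee and Huh found a strongly positive closed current with integral class on a toric fourfold that is not a weak limit of effective cycles. We study how far a current can be from all such limits. On every compact K\"ahler manifold $(X,\omega)$ of dimension $n$, and for every $2\le p\le n-2$, we construct a smooth strongly positive closed form $\mathscr T$ in the class of $\omega^{n-p}$ with
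\[
\|\mathscr T-\mathscr S\|\ge\Big(1-\tbinom np^{-c}\Big)\big(\|\mathscr T\|+\|\mathscr S\|\big)
\]
for all weak limits $\mathscr S$ of effective $p$-cycles. The norm is the mass, and $c>0$ is an absolute constant. The estimate is optimal up to the value of $c$. The proof uses a Hodge index inequality for forms that are not closed.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this article is to measure the failure of the Hodge conjecture for strongly positive currents proposed in \cite{Dem82}. We start with the terminology needed for the statements, for which our reference is \cite[Chapter III]{DemBook}.

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n=p+q$. A $(p,p)$-form is \emph{strongly positive} if at each point it is a nonnegative combination of products
\[
i\ell_1\wedge\overline\ell_1\wedge\ldots\wedge i\ell_p\wedge\overline\ell_p,
\]
with $\ell_j$ of type $(1,0)$. We write $\varphi\le\psi$ when $\psi-\varphi$ is strongly positive. A current of bidimension $(p,p)$ is \emph{positive} if it is nonnegative on strongly positive forms. It is \emph{strongly positive} if it is nonnegative on all real forms with nonnegative restriction to every complex $p$-plane. Strongly positive $(q,q)$-forms are examples of the latter, and so are the \emph{effective $p$-cycles} $\sum_j\lambda_j[Z_j]$, where the $\lambda_j$ are nonnegative real numbers and the $Z_j$ are $p$-dimensional subvarieties.

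The \emph{mass} of a real current $\mathscr R$ of bidimension $(p,p)$ with measure coefficients is the norm
\[
\|\mathscr R\|:=\sup\big\{\langle\mathscr R,\varphi\rangle \mid \text{$\varphi$ is continuous and $-\omega^p\le\varphi\le\omega^p$}\big\}.
\]
For a positive current it equals the degree $\langle\mathscr R,\omega^p\rangle$.

When $X$ is projective, Demailly considered two assertions about closed real currents $\mathscr T$ of bidimension $(p,p)$ whose class lies in the real span of the Hodge classes:
\begin{enumerate}
\item[($\mathrm{HC}'$)] Every such $\mathscr T$ is a weak limit of differences of effective $p$-cycles.
\item[($\mathrm{HC}^+$)] Every such $\mathscr T$ that is strongly positive is a weak limit of effective $p$-cycles.
\end{enumerate}
The first is equivalent to the Hodge conjecture \cite[Theorem 13.40]{DemAM}. The second implies the Hodge conjecture and is true for $q=1$ \cite{Dem82}. Babaee and Huh disproved $\mathrm{HC}^+$ with a tropical current of bidimension $(2,2)$ on a toric fourfold \cite[Theorem 1.1]{BH}, and Adiprasito and Babaee gave toric examples for all $2\le p\le n-2$ \cite{AB}. These currents are extremal, and their classes violate the Hodge index theorem: in the language of \cite{Bab}, they are not Lorentzian. The arguments give no estimate for the distance to the limits of effective cycles.

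In Theorem \ref{Main}, we show that this distance can be nearly as large as the triangle inequality allows, on every manifold and in the class of $\omega^q$.

\begin{theorem}\label{Main-Intro}
There is an absolute constant $c>0$ with the following property. If $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$ and $2\le p\le n-2$, then there is a nowhere vanishing smooth strongly positive closed $(q,q)$-form $\mathscr T$ on $X$ such that:
\begin{enumerate}[(1)]
\item The form $\mathscr T$ is cohomologous to $\omega^q$.
\item Every weak limit $\mathscr S$ of effective $p$-cycles satisfies
\[
\|\mathscr T-\mathscr S\|\ge\bigg(1-\binom np^{-c}\bigg)\big(\|\mathscr T\|+\|\mathscr S\|\big).
\]
\end{enumerate}
\end{theorem}

If $X$ is projective and $\omega$ has integral class, then $\mathscr T$ is a counterexample to $\mathrm{HC}^+$. The theorem says much more: as $n$ grows, $\mathscr T$ becomes singular with respect to all limits of effective cycles, uniformly in $p$. For example, it bounds from below the cost of the approximations provided by $\mathrm{HC}'$.

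\begin{corollary}\label{Cor-Intro}
Let $\mathscr T$ be as in Theorem \ref{Main-Intro}.
\begin{enumerate}[(1)]
\item If $\mathscr S$ is a weak limit of effective $p$-cycles and $\mathscr S-\mathscr T$ is positive, then
\[
\|\mathscr S\|\ge\Big(2\tbinom np^{c}-1\Big)\|\mathscr T\|.
\]
\item If $\mathscr T=\lim_i(\mathscr Z_i^+-\mathscr Z_i^-)$ for effective $p$-cycles $\mathscr Z_i^\pm$, then
\[
\liminf_{i\to\infty}\|\mathscr Z_i^-\|\ge2\Big(\tbinom np^{c}-1\Big)\|\mathscr T\|.
\]
\end{enumerate}
\end{corollary}

These factors grow like a power of $n$ already for surfaces in $\mathbb P^n$, and exponentially in the middle dimension. The binomial coefficient is the correct scale throughout the range: by Proposition \ref{Sharp}, Theorem \ref{Main-Intro} is false on every polarized manifold if $\binom np^{-c}$ is replaced by a number smaller than $1/(\binom np+1)$. We do not determine the best exponent. The one given by our proof is effective but very small.

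In Section \ref{SectionConstruction}, we construct an explicit periodic strongly positive closed form on $\mathbb C^2\times\mathbb C^2$. Like a tropical current in logarithmic coordinates, it depends only on the real parts of the variables. Its main coefficient is modeled on the nonsignaling correlations of Popescu and Rohrlich \cite{PR}, in the version over a finite field studied in \cite{BM,BS}.

In Section \ref{SectionFourier}, we show that analytic surfaces cannot imitate this form. The tool is the following inequality, Theorem \ref{Index}. Here $\tr\gamma=\gamma\wedge\omega/\omega^2$, and $R=(1-\Delta)^{-1}$ is the Dirichlet resolvent.

\begin{theorem}
On a compact K\"ahler surface with pseudoconvex boundary, every smooth $(1,1)$-form $\gamma$ supported in the interior satisfies
\[
\int\gamma\wedge\overline\gamma\le\|R\tr\gamma\|_2^2+C\|\gamma\|_2\|d\gamma\|_2,
\]
where $C$ is an absolute constant.
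\end{theorem}

The use of the Hodge index theorem as an obstruction comes from \cite{BH}. The proof of the inequality is a Bochner--Reilly argument; compare \cite{Wang} for K\"ahler manifolds with boundary and \cite{SvH} for mixed volumes. We apply it in the way Hilbert space geometry is applied in Tsirelson's bound for quantum correlations \cite{Tsi}.

The resulting obstruction is strong only when two of the six coordinate areas in $\mathbb C^4$ are given a very large weight, which no K\"ahler metric does. In Section \ref{SectionAmplification}, we produce such weights in high dimension by adding exact forms to the volume form, following a sparse random graph. A decomposition of the set of coordinate $p$-planes into products then gives a gain of $\binom np^c$. In Section \ref{SectionLast}, we insert these periodic constructions into small balls of $X$, by the relaxation method of the calculus of variations \cite{Dac}.

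\section{Construction of a periodic current}\label{SectionConstruction}

\subsection{}

Let $z_1,\ldots,z_n$ be the coordinates of $\mathbb C^n$, with real parts $x_1,\ldots,x_n$. For $I\subseteq[n]:=\{1,\ldots,n\}$, put
\[
\sigma_j:=\frac i2\,dz_j\wedge d\overline z_j,\qquad\sigma_I:=\bigwedge_{j\in I}\sigma_j,\qquad\beta:=\sum_{j=1}^n\sigma_j .
\]
A form is \emph{diagonal} if it is a combination of the $\sigma_I$ with function coefficients. We normalize $dd^c=2i\partial\overline\partial$, so that $dd^cg(x_j)=g''(x_j)\sigma_j$. Strongly positive forms span the real $(k,k)$-forms, and $\beta^k$ is the average of a nonzero one over the unitary group. Hence $\beta^k$ is in the interior of the strongly positive cone.

\emph{Periodic} means invariant under translation by $\mathbb Z[i]^n$. The average of a periodic form $\Phi$, taken coefficient by coefficient, is denoted $\av\Phi$. We write $\ee(u)=\exp(2\pi iu)$. The letter $C$ stands for absolute constants which may change from line to line.

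\subsection{}\label{SubsectionP}

Fix an integer $K\ge2$, and choose a prime $r$ with $K^2\le r\le2K^2$. Let $M=C_1K^4$, where $C_1\ge2$ is an absolute integer constant to be chosen in Proposition \ref{Theta}. Take a smooth partition of unity $(\chi_a)_{a\in\mathbb Z/r}$ on $\mathbb R/\mathbb Z$ such that $\chi_a$ is supported in $[\frac{a-1}r,\frac{a+1}r]$ and
\[
\int\chi_a=\frac1r,\qquad|\chi_a'|\le Cr,\qquad|\chi_a''|\le Cr^2 .
\]
Let $F$ be the Fej\'er kernel
\[
F(u):=\frac1K\Big(\frac{\sin\pi Ku}{\sin\pi u}\Big)^2=\sum_{|k|<K}c_k\,\ee(ku),\qquad c_k=1-\frac{|k|}K .
\]

\begin{definition}
The periodic function $P=P_K\ge0$ and the constant form $\Pi$ on $\mathbb C^4$ are
\begin{align*}
P&:=\sum_{a,b\in\mathbb Z/r}\chi_a(x_1)\chi_b(x_3)\,F\Big(Mx_2+Mx_4-\frac{ab}r\Big),\\
\Pi&:=(\sigma_1+\sigma_2)\wedge(\sigma_3+\sigma_4).
\end{align*}
\end{definition}

Expanding $F$, we get
\begin{equation}\label{Expansion}
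P=1+\sum_{0<|k|<K}c_k\sum_{a,b}\ee\Big(-\frac{kab}r\Big)\,\chi_a(x_1)\ee(kMx_2)\,\chi_b(x_3)\ee(kMx_4).
\end{equation}
For $|u|\le\frac12$ we have $F(u)\le\min(K,1/(4Ku^2))$, so $\int\sqrt F\le CK^{-1/3}$. Since the square root is subadditive and $\int\sqrt{\chi_a}\le2/r$, it follows that
\begin{equation}\label{Moments}
\av P=1,\qquad\av\sqrt P\le CK^{-1/3},\qquad\lim_{K\to\infty}\av P^2=\infty .
\end{equation}
The last assertion comes from H\"older's inequality $\av P\le(\av\sqrt P)^{2/3}(\av P^2)^{1/3}$.

\begin{proposition}\label{Theta}
If $C_1$ is large enough, then for every $K\ge 2$ there is a smooth periodic closed real $(2,2)$-form $\Theta=\Theta_K$ on $\mathbb C^4$ with
\[
\Theta\ge P\sigma_{24},\qquad\av\Theta=\sigma_{24}+K^{-1}\Pi .
\]
\end{proposition}

\begin{proof}
Let $\phi_{ak}(s,t)=-(2\pi kM)^{-2}\chi_a(s)\ee(kMt)$, and define
\[
\Theta:=\sigma_{24}+K^{-1}\Pi+\sum_{0<|k|<K}c_k\sum_{a,b}\ee\Big(-\frac{kab}r\Big)\,dd^c\phi_{ak}(x_1,x_2)\wedge dd^c\phi_{bk}(x_3,x_4).
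\]
The sum is real and has a periodic primitive. Thus $\Theta$ is closed and has the stated average. Since $M\ge r$,
\[
dd^c\phi_{ak}(x_1,x_2)=\chi_a(x_1)\ee(kMx_2)\,\sigma_2+O(r/M),
\]
and at each point at most two values of $a$ contribute. The same holds for the second factor. Comparing with \eqref{Expansion}, we find
\[
\Theta=P\sigma_{24}+K^{-1}\Pi+E,\qquad|E|\le\frac{CKr}M\le\frac{2C}{C_1K}.
\]
At each point, $E$ is in the span of the products $\alpha\wedge\alpha'$ of a real $(1,1)$-form in $z_1,z_2$ and a real $(1,1)$-form in $z_3,z_4$. With $\beta'=\sigma_1+\sigma_2$ and $\beta''=\sigma_3+\sigma_4$, we have
\[
2(\Pi+\alpha\wedge\alpha')=(\beta'+\alpha)\wedge(\beta''+\alpha')+(\beta'-\alpha)\wedge(\beta''-\alpha').
\]
This is strongly positive for small $\alpha$ and $\alpha'$. By convexity, so is a neighborhood of $\Pi$ in that span. Therefore $K^{-1}\Pi+E\ge0$ when $C_1$ is large.
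\end{proof}

\section{Fourier analysis on analytic surfaces}\label{SectionFourier}

\subsection{}

Let $(Y,\omega)$ be a compact K\"ahler surface with smooth boundary. We assume that the boundary is pseudoconvex: if $\rho$ is a defining function, negative in the interior, then $d^c\rho\wedge dd^c\rho\ge0$ on $\partial Y$. For $(1,1)$-forms $\gamma$ and functions $u$, set
\[
\gamma\wedge\omega=(\tr\gamma)\,\omega^2,\qquad\Delta u:=\tr dd^cu .
\]
The norm $\|\cdot\|_2$ is the $L^2$-norm for the metric $\omega$ and the measure $\omega^2$. For smooth $g$, let $Rg$ be the solution of
\[
u-\Delta u=g,\qquad u|_{\partial Y}=0,
\]
which is smooth up to the boundary. Integration by parts and the maximum principle give
\[
\|Rg\|_2\le\|g\|_2,\qquad\|dRg\|_2\le C\|g\|_2,\qquad |Rg|\le Rh\ \text{ if }|g|\le h .
\]

\begin{theorem}\label{Index}
Every smooth complex $(1,1)$-form $\gamma$ supported in the interior of $Y$ satisfies
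\[
\int_Y\gamma\wedge\overline\gamma\le\|R\tr\gamma\|_2^2+C\|\gamma\|_2\|d\gamma\|_2 .
\]
\end{theorem}

\begin{proof}
Treating real and imaginary parts separately, we may assume that $\gamma$ is real. Let $u=R\tr\gamma$, so that $\tr(\gamma+dd^cu)=u$. The product of two real numbers is at most the square of their mean. Applied to the eigenvalues of $\gamma+dd^cu$, this gives
\[
\int_Y\gamma^2+2\int_Y\gamma\wedge dd^cu+\int_Y(dd^cu)^2\le\|u\|_2^2 .
\]
Write $u=g\rho$ near the boundary. By Stokes' theorem,
\[
\int_Y(dd^cu)^2=\int_{\partial Y}d^cu\wedge dd^cu=\int_{\partial Y}g^2\,d^c\rho\wedge dd^c\rho\ge0,
\]
and
\[
\Big|\int_Y\gamma\wedge dd^cu\Big|=\Big|\int_Yd\gamma\wedge d^cu\Big|\le C\|d\gamma\|_2\|\gamma\|_2 .\qedhere
\]
\end{proof}

For a vector $\alpha=(\alpha_a)$ of forms or functions, we write $\|\alpha\|_2^2=\sum_a\|\alpha_a\|_2^2$ and apply $d$ and $R\tr$ to each entry.

\begin{corollary}\label{Unitary}
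Let $(u_{ab})$ be a unitary matrix. Let $\alpha=(\alpha_a)$ and $\alpha'=(\alpha'_b)$ be vectors of forms as in Theorem \ref{Index}, with $\alpha_a\wedge\overline{\alpha_b}=\alpha'_a\wedge\overline{\alpha'_b}=0$ for all $a,b$. Then
\begin{multline*}
\Big|\sum_{a,b}u_{ab}\int_Y\alpha_a\wedge\alpha'_b\Big|\le\|R\tr\alpha\|_2^2+\|R\tr\alpha'\|_2^2\\
+C\big(\|\alpha\|_2+\|\alpha'\|_2\big)\big(\|d\alpha\|_2+\|d\alpha'\|_2\big).
\end{multline*}
\end{corollary}

\begin{proof}
The hypothesis and the right-hand side are unchanged when $\alpha'$ is multiplied by a unitary matrix. We may therefore assume that $(u_{ab})$ is the identity and that the sum is real and nonnegative. Apply Theorem \ref{Index} to $\gamma_a=\alpha_a+\overline{\alpha'_a}$, for which $\gamma_a\wedge\overline{\gamma_a}=2\operatorname{Re}(\alpha_a\wedge\alpha'_a)$, and sum over $a$.
\end{proof}

\subsection{}

Let $D$ be the open unit ball of $\mathbb C^n$. For an analytic set $Z$ of pure dimension $p$, let $\vol(Z)=\int_Z\beta^p/p!$. If $\Phi$ is a periodic form and $m$ is a positive integer, $\Phi^{(m)}$ denotes the form whose coefficients at $z$ are those of $\Phi$ at $mz$.

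\begin{definition}
A smooth periodic real $(p,p)$-form $\Phi$ on $\mathbb C^n$ is \emph{asymptotically nonpositive} if, for every smooth $w\ge0$ with compact support in $D$ and every $\epsilon>0$, there is $m_0$ such that
\[
\int_Zw^2\,\Phi^{(m)}\le\epsilon\vol(Z)
\]
for all $m\ge m_0$ and all analytic subsets $Z\subseteq D$ of pure dimension $p$.
\end{definition}

These forms make up a convex cone.

\begin{theorem}\label{Bell}
There is an absolute constant $C_0$ with the following property. For $K\ge2$, let
\[
\Phi_K:=P\sigma_{13}-C_0\Pi-C_0K^{14}(\sigma_{12}+\sigma_{34}).
\]
Then $\Phi_K\wedge\sigma_J$ is asymptotically nonpositive on $\mathbb C^n$ for all $n\ge4$ and $J\subseteq\{5,\ldots,n\}$.
\end{theorem}

In contrast, the average of $\Theta_K\wedge\Phi_K/\sigma_{1234}$ is at least $\av P^2-3C_0$, which is positive for large $K$.

\begin{proof}
Let $Z_y$ be the fiber of $Z$ over $y\in\mathbb C^J$. For almost every $y$ it is empty or of pure dimension $2$, and by Fubini's theorem
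\[
\int_Zw^2\Phi_K^{(m)}\wedge\sigma_J=\int_{\mathbb C^J}\Big(\int_{Z_y}w^2\Phi_K^{(m)}\Big)dy,\qquad\int_{\mathbb C^J}\vol(Z_y)\,dy\le\vol(Z).
\]
So we may assume that $J$ is empty. After a dilation by $m$, we have to bound $\int_Zw_m^2\Phi_K$, where $w_m(z)=w(z/m)$ and $Z$ is a nonempty surface of finite volume in $mD$. The first and second derivatives of $w_m$ are $O(1/m)$.

Choose a closed ball in $mD$, centered at the origin, whose interior meets $Z$ and contains the support of $w_m$. Resolve the singularities of $Z$ near this ball by finitely many blow-ups, and let $Y$ be the inverse image of the ball. For a general radius, $Y$ is a compact K\"ahler surface with smooth pseudoconvex boundary. We pull back all forms to $Y$ without changing their names.

Fix $0<\delta<1$, and put $\beta_4=\sigma_1+\sigma_2+\sigma_3+\sigma_4$. Let $\omega$ be the sum of $\beta_4+\delta\beta$ and a K\"ahler form on $Y$, the latter so small that
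\[
\int_Y(\omega^2-\beta_4^2)\le7\delta\vol(Z).
\]
The forms $dz_1,\ldots,dz_4$ have pointwise norm at most $C$ for $\omega$, and the other $dz_j$ have norm at most $C/\sqrt\delta$. Set
\[
V:=\|w_m\|_2^2,\qquad W:=\int_Yw_m^2(\sigma_{12}+\sigma_{34}).
\]
We write $o$ for any quantity bounded by $\epsilon_m\vol(Z)$, where $\epsilon_m\to0$ depends on $n,w,K,\delta$ but not on $Z$.

Fix $k$ with $0<|k|<K$, and consider
\[
\alpha_a:=w_m\chi_a(x_1)\ee(kMx_2)\,\sigma_1,\qquad\alpha'_b:=w_m\chi_b(x_3)\ee(kMx_4)\,\sigma_3 .
\]
We claim that
\begin{equation}\label{Three}
\|\alpha\|_2^2\le CV,\qquad\|d\alpha\|_2^2\le CK^2M^2W+o,\qquad\|R\tr\alpha\|_2^2\le CV/r+o,
\end{equation}
and symmetrically for $\alpha'$. The first estimate holds because $\sum_a\chi_a^2\le1$. For the second, note that $dx_1\wedge\sigma_1=0$, that the terms with $dw_m$ contribute $o$, and that on the surface $Y$
\[
|dx_2\wedge\sigma_1|^2\,\omega^2\le C|dz_1\wedge dz_2|^2\,\omega^2\le C\sigma_{12}.
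\]
For the third, let $g_a$ be the function on $\mathbb R/\mathbb Z$ with $g_a''=\chi_a-1/r$ and $g_a(0)=0$. Then $|g_a|\le2/r$, and
\[
|\tr\alpha_a|=w_m\chi_a(x_1)\tr\sigma_1=\frac1r\,w_m\tr\sigma_1+\Delta\big(w_mg_a(x_1)\big)+O(1/m),
\]
with an error term uniform in $Z$. We have $0\le\tr\sigma_1\le1$, and $R\Delta h=Rh-h$ when $h$ is supported in the interior. The properties of $R$ therefore give
\[
\|R\tr\alpha_a\|_2^2\le CV/r^2+o .
\]
Summing over the $r$ values of $a$ proves \eqref{Three}.

As $k$ is invertible modulo $r$, the matrix with entries $r^{-1/2}\ee(-kab/r)$ is unitary. We apply Corollary \ref{Unitary} for each $k$ in \eqref{Expansion}, and obtain
\begin{align*}
\int_Zw_m^2(P-1)\sigma_{13}&\le CK\sqrt r\,\Big(\frac Vr+KM\sqrt{VW}\Big)+o\\
&\le C\big(V+K^7\sqrt{VW}\big)+o\ \le\ C\big(V+K^{14}W\big)+o .
\end{align*}
Finally, $\sigma_{13}\le\Pi$, and the identity $\beta_4^2=2(\Pi+\sigma_{12}+\sigma_{34})$ shows that
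\[
V\le2\int_Zw_m^2\Pi+2W+7\delta(\sup w^2)\vol(Z).
\]
For a large absolute constant $C_0$, we conclude that
\[
\int_Zw_m^2\Phi_K\le C\delta(\sup w^2)\vol(Z)+o .
\]
It remains to take $\delta$ small and then $m$ large.
\end{proof}

\subsection{}

\begin{definition}
A $(p,p)$-form on $\mathbb C^n$ is \emph{elementary} if it is of one of two kinds:
\begin{enumerate}[(1)]
\item $g\,\sigma_I$, where $g$ is a smooth periodic real function of $(z_j)_{j\in I}$ with $\av g=0$;
\item a form $\Phi_K\wedge\sigma_J$ as in Theorem \ref{Bell}, after a permutation of the coordinates.
\end{enumerate}
\end{definition}

\begin{proposition}\label{Elementary}
Elementary forms are asymptotically nonpositive.
\end{proposition}

\begin{proof}
Only the first kind needs an argument. A form of top degree and average zero on a torus is exact, so $g\sigma_I=d\psi$ with $\psi$ periodic. Since $[Z]$ is closed,
\[
\int_Zw^2(g\sigma_I)^{(m)}=-\frac1m\int_Zd(w^2)\wedge\psi^{(m)}=O(1/m)\vol(Z).\qedhere
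\]
\end{proof}

\section{Periodic currents in high dimension}\label{SectionAmplification}

\subsection{}

Let $n=p+q$ with $p,q\ge2$. The letter $I$ now denotes a $p$-element subset of $[n]$, and $I^c$ its complement.

A \emph{pair} $(T,B)$ consists of a constant strongly positive $(q,q)$-form $T$ on $\mathbb C^n$ and a constant diagonal form $B=\sum_IB_I\sigma_I$ with all $B_I>0$. For any $(q,q)$-form $T$, define $T_I$ by $T\wedge\sigma_I=T_I\sigma_{[n]}$. For a pair, the numbers $T_I$ are nonnegative, and we set
\[
f(T,B):=\sum_I\frac{T_I}{B_I}.
\]
The \emph{standard pair} is
\[
T^0:=\frac{\beta^q}{q!}=\sum_I\sigma_{I^c},\qquad B^0:=\frac{\beta^p}{p!}=\sum_I\sigma_I,\qquad\text{with } f(T^0,B^0)=\binom np .
\]
We want to make $f$ small by changes that keep $T$ closed and essentially do not increase the integrals of $B$ over analytic sets. The next definition keeps track of repeated changes of this kind.

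\begin{definition}
An \emph{oscillation} of a pair $(T,B)$ is a smooth periodic family of pairs $(\widetilde T(z),\widetilde B(z))$, $z\in\mathbb C^n$, such that
\begin{enumerate}[(1)]
\item the form $\widetilde T$ is closed and $\av\widetilde T=T$, and
\item the form $\widetilde B-B$ is a nonnegative combination of elementary forms.
\end{enumerate}
A locally bounded Borel function $v$ on the set of pairs is \emph{submean} if
\[
v(T,B)\le\av v(\widetilde T,\widetilde B)
\]
for every oscillation of every pair.
\end{definition}

\begin{theorem}\label{Amplification}
There is an absolute constant $c_2>0$ such that every submean function $v\le f$ satisfies
\[
v(T^0,B^0)\le\binom np^{1-c_2}.
\]
\end{theorem}

We first treat the cases $p=2$ and $q=2$, and then pass to products.

\subsection{}

Let $1/\eta\ge2$ be an integer. Let $\xi_I,\zeta_I$ be independent random variables, equal to $1$ with probability $\eta$ and to $0$ otherwise. Put
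\[
T_\xi:=\sum_I\frac{\xi_I}\eta\,\sigma_{I^c},\qquad B_\zeta:=\sum_I\Big(\frac34+\frac{\zeta_I}{4\eta}\Big)\sigma_I .
\]

\begin{lemma}\label{Random}
If $v$ is submean, then $v(T^0,B^0)$ is at most $\mathbb E\,v(T_\xi,B_\zeta)$, and also at most $\mathbb E\,v(T_\xi,B^0)$.
\end{lemma}

\begin{proof}
We realize the variables as periodic functions. Each is taken to be the indicator of the vanishing of one digit of some $x_j$ modulo $1$ in base $1/\eta$. We use $j\in I^c$ for $\xi_I$, we use $j\in I$ for $\zeta_I$, and we use a different digit for each variable. Mollify these step functions of one variable. This keeps their averages, keeps their values in $[0,1]$, and changes them only on a set of arbitrarily small measure. Afterwards $T_\xi$ is closed, and $B_\zeta-B^0$ is a sum of elementary forms of the first kind. Thus $(T_\xi,B_\zeta)$ and $(T_\xi,B^0)$ are oscillations of the standard pair. Their values lie in a fixed compact set of pairs, on which $v$ is bounded, so we can pass to the limit.
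\end{proof}

\subsection{}

Suppose that $p=2$ or $q=2$. We index the sets $I$ by the edges $e$ of the complete graph on $[n]$, putting $I(e)=e$ if $p=2$ and $I(e)=e^c$ otherwise. We write $\xi_e,\zeta_e,T_e,B_e$ accordingly.

A \emph{quadruple} is a sequence $Q=(j_1,j_2,j_3,j_4)$ of distinct elements of $[n]$. Its \emph{diagonals} are the edges $j_1j_2$ and $j_3j_4$. Its other four edges are its \emph{sides}, and the side $j_1j_3$ is its \emph{main edge}.

We attach to $Q$ a function $P_Q$, a $(q,q)$-form $\Theta_Q$, and a $(p,p)$-form $\Phi_Q$. If $p=2$, write $P,\Theta_K,\Phi_K$ in the variables $(z_{j_1},z_{j_2},z_{j_3},z_{j_4})$ and multiply $\Theta_K$ by $\sigma_{[n]\setminus Q}$. Otherwise, write them in the variables $(z_{j_2},z_{j_1},z_{j_4},z_{j_3})$ and multiply $\Phi_K$ by $\sigma_{[n]\setminus Q}$. In both cases $\Theta_Q$ is closed and $\Phi_Q$ is elementary. If $e$ is the main edge, then
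\begin{align*}
\Theta_Q&\ge P_Q\,\sigma_{I(e)^c},\qquad\av\Theta_Q=\sigma_{I(e)^c}+K^{-1}\sum_{\text{sides }e'}\sigma_{I(e')^c},\\
\Phi_Q&=P_Q\,\sigma_{I(e)}-C_0\sum_{\text{sides }e'}\sigma_{I(e')}-C_0K^{14}\sum_{\text{diagonals }e'}\sigma_{I(e')}.
\end{align*}

\begin{lemma}\label{Design}
Let $\mu\ge2$ be an integer, and suppose that $n\ge\mu\eta^{-5}$. There is a random family $\mathscr F$ of quadruples, defined jointly with $\xi$ and $\zeta$, such that:
\begin{enumerate}[(1)]
\item For each $Q\in\mathscr F$, we have $\xi=1$ on its sides and $\zeta=1$ on its diagonals.
\item The members of $\mathscr F$ have distinct main edges, and every edge belongs to at most $\mu^3$ members.
\item $\mathbb E|\mathscr F|\ge(1-C/\mu)\,\eta\binom n2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mark each quadruple, independently of everything else, with probability
\[
\vartheta:=\frac{\mu}{2(n-2)(n-3)\eta^5}\le\frac1n .
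\]
Call a quadruple \emph{live} if it is marked and satisfies the condition in (1).

Fix an edge $e$ and condition on $\xi_e=1$. The number of live quadruples with main edge $e$ has mean $\mu$. Two quadruples with main edge $e$ and no further common vertex are live independently. There are at most $Cn^3$ other pairs of distinct quadruples with main edge $e$, and both members of such a pair are live with probability at most $\vartheta^2\eta^5$. The variance is therefore at most $\mu+Cn^3\vartheta^2\eta^5\le C\mu$. By Chebyshev's inequality, $e$ is the main edge of a live quadruple with probability at least $1-C/\mu$.

Next, condition on a given $Q$ being live. At most $Cn^2$ quadruples share exactly two vertices with $Q$, and each is live with probability at most $\vartheta\eta^5$. At most $Cn$ others share three or four vertices with $Q$, and each is live with probability at most $\vartheta$. So the expected number of other live quadruples sharing an edge with $Q$ is at most $C\mu$. Call $Q$ \emph{crowded} if this number is at least $\mu^3$. This has conditional probability at most $C/\mu^2$.

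Hence, given $\xi_e=1$, the probability that $e$ is the main edge of some crowded live quadruple is at most $C/\mu$. We obtain $\mathscr F$ by choosing, for each edge $e$, one uncrowded live quadruple with main edge $e$ whenever there is one.
\end{proof}

\begin{proposition}\label{Base}
There is an absolute constant $0<c_1<1$ such that, if $p=2$ or $q=2$, every submean function $v\le f$ satisfies
\[
v(T^0,B^0)\le\binom n2^{1-c_1}.
\]
\end{proposition}

\begin{proof}
It is enough to prove the two bounds
\begin{equation}\label{TwoBounds}
v(T^0,B^0)\le Cn^{-1/631}\binom n2\quad\text{for large $n$},\qquad v(T^0,B^0)\le\binom n2-\delta_n\quad\text{for all $n\ge4$},
\end{equation}
where $\delta_n>0$ does not depend on $v$.

For the first, set
\[
\mu=\lfloor n^{1/631}\rfloor\ge2,\qquad K=\mu^9,\qquad\eta=K^{-14},\qquad s=\frac1{4C_0\mu^3},\qquad t=\frac{1-1/\mu}\eta .
\]
Lemma \ref{Design} applies. Fix an outcome of $\xi,\zeta,\mathscr F$, and define
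\[
\widetilde T:=T_\xi+t\sum_{Q\in\mathscr F}(\Theta_Q-\av\Theta_Q),\qquad\widetilde B:=B_\zeta+s\sum_{Q\in\mathscr F}\Phi_Q .
\]
The coefficient of the diagonal form $\sum_Q\av\Theta_Q$ at an edge $e$ is zero if $\xi_e=0$, and is at most $1+\mu^3/K\le1+1/\mu$ otherwise. Hence $t\sum_Q\av\Theta_Q\le T_\xi$, and
\[
\widetilde T=t\sum_{Q\in\mathscr F}P_Q\,\sigma_{I(e_Q)^c}+T',\qquad T'\ge0,\qquad\av\sum_eT'_e=\frac1\eta\sum_e\xi_e-t|\mathscr F|,
\]
where $e_Q$ is the main edge of $Q$. The negative terms of $s\sum_Q\Phi_Q$ remove at most $1/4$ from the coefficient of $B_\zeta$ at $e$ if $\zeta_e=0$, and at most $1/(4\eta)$ if $\zeta_e=1$. Hence
\[
\widetilde B_e\ge\tfrac12\ \text{ for all $e$},\qquad\widetilde B_{e_Q}\ge\tfrac12+sP_Q\ge\sqrt{2sP_Q}\ \text{ for $Q\in\mathscr F$}.
\]
Thus $(\widetilde T,\widetilde B)$ is an oscillation of $(T_\xi,B_\zeta)$, and
\[
v(T_\xi,B_\zeta)\le\av f(\widetilde T,\widetilde B)\le t|\mathscr F|\,\frac{\av\sqrt P}{\sqrt{2s}}+2\Big(\frac1\eta\sum_e\xi_e-t|\mathscr F|\Big).
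\]
By \eqref{Moments}, $\av\sqrt P/\sqrt{2s}\le C\mu^{-3/2}$. Also $|\mathscr F|\le\sum_e\xi_e$. Taking expectations and using Lemmas \ref{Random} and \ref{Design}, we get $v(T^0,B^0)\le(C/\mu)\binom n2$. This is the first bound in \eqref{TwoBounds}.

For the second, take $\eta=1/2$, and use \eqref{Moments} to fix $K$ with $\av P^2>8C_0$. Fix a quadruple $Q$, and let $\xi^*$ be the outcome that equals $1$ exactly on the sides of $Q$. For small $s\ge0$, the forms
\[
\widetilde T:=T_{\xi^*}+\Theta_Q-\av\Theta_Q\ \ge\ \Theta_Q,\qquad\widetilde B:=B^0+s\Phi_Q
\]
are an oscillation of $(T_{\xi^*},B^0)$. The average of $\widetilde T_e$ is $2$ on the sides of $Q$ and $0$ on its diagonals. Therefore
\[
\frac d{ds}\Big|_{s=0}\av f(\widetilde T,\widetilde B)=-\av\big(\widetilde T_{e_Q}P_Q\big)+8C_0\le-\av P^2+8C_0<0 .
\]
At $s=0$ we have $\av f(\widetilde T,\widetilde B)=f(T_{\xi^*},B^0)$. So $v(T_{\xi^*},B^0)$ is smaller than $f(T_{\xi^*},B^0)$ by a positive amount independent of $v$. The outcome $\xi^*$ has positive probability, and $\mathbb Ef(T_\xi,B^0)=\binom n2$. Lemma \ref{Random} now gives the second bound.
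\end{proof}

\subsection{}

We return to arbitrary $p,q\ge2$. A \emph{box} is a collection of $p$-element subsets of $[n]$ of the form
\[
\mathscr B=\big\{I_0\cup I_1\cup\ldots\cup I_k\mid I_j\subseteq G_j\text{ and }|I_j|=p_j\text{ for }1\le j\le k\big\}.
\]
Here $k\ge0$, the sets $I_0,G_1,\ldots,G_k$ are fixed and disjoint, $|G_j|\ge4$, and $p_j$ is $2$ or $|G_j|-2$. Thus $|\mathscr B|=\prod_j\binom{|G_j|}2$.

\begin{lemma}\label{Boxes}
There is an absolute constant $\kappa>0$ such that the $p$-element subsets of $[n]$ can be partitioned into at most $\binom np^{1-\kappa}$ boxes.
\end{lemma}

\begin{proof}
Complementation takes boxes to boxes, so we may assume that $p\le q$.

Suppose first that $n\ge300p$. Let $k=\lfloor(p+1)/3\rfloor$, so that $p/4\le k\le p/2$. For $I=\{i_1<\cdots<i_p\}$, put $i_0=0$, $i_{p+1}=n+1$, and
\[
G_j:=\{i\mid i_{3j-3}<i<i_{3j}\},\qquad1\le j\le k .
\]
Each $G_j$ contains exactly two elements of $I$. Letting these two elements vary within $G_j$, for all $j$ with $|G_j|\ge4$, produces a box. The sets $G_j$ are the same for all members of this box, so the boxes form a partition. A box is determined by the $p-2k$ elements of $I$ outside the $G_j$, together with at most three choices for each $G_j$ with $|G_j|\le3$. The number of boxes is at most
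\[
3^k\binom n{p-2k}\le\Big(\frac{6\mathrm en}p\Big)^{p/2}\le\Big(\frac np\Big)^{3p/4}\le\binom np^{3/4}.
\]

Suppose next that $n<300p$. Fix $l=\lfloor n/4\rfloor$ disjoint $4$-element subsets of $[n]$. To $I$ we associate the box obtained by varying $I$ within those subsets that it meets in exactly two elements. This is again a partition, and the number $L$ of boxes is the coefficient of $x^p$ in
\[
\big((1+x)^4-5x^2\big)^l(1+x)^{n-4l}.
\]
Take $x=p/q\in[1/300,1]$. Then $\binom npx^p$ is a largest term of the expansion of $(1+x)^n$, and so
\[
L\Big/\binom np\le(n+1)\Big(1-\frac{5x^2}{(1+x)^4}\Big)^l .
\]
For a small absolute $\kappa>0$ and all large $n$, this is at most $2^{-\kappa n}\le\binom np^{-\kappa}$. In the finitely many remaining cases we have $L<\binom np$, because some box has more than one member, and it suffices to decrease $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Amplification}]
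Take a partition as in Lemma \ref{Boxes}, with $L$ boxes. For each box $\mathscr B$ and each of its sets $G_j$, choose a pair $(T_{\mathscr B,j},B_{\mathscr B,j})$ on $\mathbb C^{G_j}$, with $B_{\mathscr B,j}$ of bidegree $(p_j,p_j)$. These assemble to a pair on $\mathbb C^n$:
\[
T:=\sum_{\mathscr B}\sigma_{I_0'}\wedge\bigwedge_jT_{\mathscr B,j},\qquad B:=\sum_{\mathscr B}\sigma_{I_0}\wedge\bigwedge_jB_{\mathscr B,j},
\]
where $I_0'$ is the complement of $I_0\cup G_1\cup\ldots\cup G_k$. The terms indexed by $\mathscr B$ contribute to $T_I$ and $B_I$ only when $I\in\mathscr B$. Consequently
\begin{equation}\label{Multilinear}
v(T,B)\le f(T,B)=\sum_{\mathscr B}\prod_jf(T_{\mathscr B,j},B_{\mathscr B,j}).
\end{equation}

The product of an elementary form on $\mathbb C^{G_j}$ with $\sigma_J$ is elementary when $J$ is disjoint from $G_j$. So an oscillation of one of the chosen pairs, the others being fixed, assembles to an oscillation of $(T,B)$. Thus $v(T,B)$ is submean as a function of each chosen pair separately.

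If a submean function of the pair on $\mathbb C^{G_j}$ is at most $\lambda f+\lambda'$, with constants $\lambda\ge0$ and $\lambda'$, then by Proposition \ref{Base} its value at the standard pair is at most $\lambda\binom{|G_j|}2^{1-c_1}+\lambda'$. Starting from \eqref{Multilinear}, we use this to replace the chosen pairs by the standard ones, one at a time. The standard pairs assemble to $(T^0,B^0)$. By concavity, we arrive at
\[
v(T^0,B^0)\le\sum_{\mathscr B}|\mathscr B|^{1-c_1}\le L^{c_1}\binom np^{1-c_1}\le\binom np^{1-c_1\kappa}.\qedhere
\]
\end{proof}

\section{The distance to effective cycles}\label{SectionLast}

\subsection{}

We write $N=\binom np$. In this section we prove the following statement, with $c=c_2/3$.

\begin{theorem}\label{Main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $2\le p\le n-2$. There is a nowhere vanishing smooth strongly positive closed $(q,q)$-form $\mathscr T$, cohomologous to $\omega^q$, such that
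\[
\|\mathscr T-\mathscr S\|\ge(1-N^{-c})\big(\|\mathscr T\|+\|\mathscr S\|\big)
\]
for every weak limit $\mathscr S$ of effective $p$-cycles.
\end{theorem}

Corollary \ref{Cor-Intro} follows at once. In (1), the left-hand side equals $\|\mathscr S\|-\|\mathscr T\|$. In (2), if the lower limit is finite, it is realized along a subsequence for which $\mathscr Z_i^-$ converges, and (1) applies to the limit of $\mathscr Z_i^+$.

Before the proof, we check that only the exponent can be improved. The way Yau's theorem is used here is borrowed from \cite{Chi,Pop}.

\begin{proposition}\label{Sharp}
Suppose that $\omega$ has integral class. Let $\mathscr T$ be any nowhere vanishing smooth strongly positive closed $(q,q)$-form cohomologous to $\omega^q$. Then some weak limit $\mathscr S$ of effective $p$-cycles satisfies
\[
\|\mathscr T-\mathscr S\|\le\Big(1-\frac1{N+1}\Big)\big(\|\mathscr T\|+\|\mathscr S\|\big).
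\]
\end{proposition}

\begin{proof}
By \cite{Yau}, there is a K\"ahler form $\alpha$ cohomologous to $\omega$ with $\alpha^n=\mathscr T\wedge\omega^p$. By \cite{Tian}, $\alpha$ is a uniform limit of rescaled Fubini--Study forms of projective embeddings of $X$. The $q$-th power of a Fubini--Study form is an average of linear sections, so $\mathscr S:=\alpha^q$ is a weak limit of effective cycles.

Write $\mathscr T\wedge\alpha^p=h\alpha^n$. The function $h$ has mean $1$ with respect to $\alpha^n$. View $(q,q)$-forms at a point as Hermitian forms on $\bigwedge^qT_xX$. Then $\mathscr T$ is positive semidefinite, and its trace with respect to $\alpha^q$ is $Nh$. Hence $Nh\mathscr S-\mathscr T$ is a positive current. Put $\mathscr R=\mathscr T/(1+Nh)$. Both $\mathscr T-\mathscr R$ and $\mathscr S-\mathscr R$ are positive, so
\[
\|\mathscr T-\mathscr S\|\le\|\mathscr T\|+\|\mathscr S\|-2\|\mathscr R\| .
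\]
We have $\|\mathscr T\|=\|\mathscr S\|=\int_X\alpha^n$, and Jensen's inequality gives
\[
\|\mathscr R\|=\int_X\frac{\alp^n}{1+Nh}\ge\frac1{N+1}\int_X\alpha^n .\qedhere
\]
\end{proof}

\subsection{}

We now define the submean function to which Theorem \ref{Amplification} will be applied. Averages over the unit ball are denoted $\av_D$. For a real $(q,q)$-form $T$ and a diagonal $(p,p)$-form $B$, set
\[
\ell(T,B):=\sum_IT_I\max(1-B_I,0).
\]
Since $1-u\le1/(4u)$ for $u>0$, we have $\ell\le f/4$ on pairs.

\begin{definition}\label{Perturbation}
Let $\epsilon>0$. An \emph{$\epsilon$-perturbation} of a pair $(T,B)$ consists of a real $(q-1,q-1)$-form $U$ and a real diagonal $(p,p)$-form $\Phi$, both smooth with compact support in $D$, such that:
\begin{enumerate}[(1)]
\item At each point, $T+\epsilon T^0+dd^cU$ is in the interior of the strongly positive cone, and all the diagonal coefficients of $B+\Phi$ are positive.
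\item $\int_Z\Phi\le\epsilon\vol(Z)$ for every analytic subset $Z\subseteq D$ of pure dimension $p$.
\end{enumerate}
We let $v_\epsilon(T,B)$ be the infimum of $\av_D\ell(T+dd^cU,B+\Phi)$ over all $\epsilon$-perturbations.
\end{definition}

The zero perturbation is allowed, so $-\epsilon N\le v_\epsilon\le\ell$. An $\epsilon$-perturbation of a pair is also one of all nearby pairs, so $v_\epsilon$ is upper semicontinuous. As $\epsilon$ decreases to $0$, the functions $v_\epsilon$ increase to a Borel function $v_0$ with $0\le v_0\le\ell$.

A perturbation can be moved to any ball $z_0+\varrho D$: compose the coefficients with $z\mapsto(z-z_0)/\varrho$, and multiply those of $U$ by $\varrho^2$. This preserves both conditions and the average of $\ell$.

\begin{lemma}\label{Insertion}
If $(U,\Phi)$ is an $\epsilon$-perturbation of $(T,B)$, then
\[
v_{2\epsilon}(T,B)\le\av_Dv_\epsilon(T+\epsilon T^0+dd^cU,\ B+\Phi).
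\]
\end{lemma}

\begin{proof}
Let $A(z)$ be the pair on the right-hand side, and let $h$ be a continuous function on $\overline D$ with $h>v_\epsilon(A)$. For each $z_0\in D$, choose an $\epsilon$-perturbation of $A(z_0)$ for which the average of $\ell$ is less than $h(z_0)$. Move it to a ball centered at $z_0$ and add it to the variable pair $A(z)$. If the ball is small enough, condition (1) of Definition \ref{Perturbation} still holds, and the integral of $\ell$ over the ball is less than that of $h$.

By Vitali's covering theorem, finitely many disjoint balls of this kind cover $D$ up to a set of arbitrarily small measure. On that set $\ell(A)$ and $h$ are bounded. Adding the perturbations in these balls to $(U,\Phi)$ gives a $2\epsilon$-perturbation of $(T,B)$, where condition (2) holds because the balls are disjoint. Dropping the term $\epsilon T^0$ from $A$ does not increase $\ell$. Hence $v_{2\epsilon}(T,B)\le\av_Dh$. As $v_\epsilon(A)$ is bounded and upper semicontinuous, we may let $h$ decrease to it.
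\end{proof}

\begin{proposition}\label{Submean}
The function $v_0$ is submean.
\end{proposition}

\begin{proof}
Let $(\widetilde T,\widetilde B)$ be an oscillation of $(T,B)$. The $dd^c$-lemma on the torus $\mathbb C^n/\mathbb Z[i]^n$ gives a smooth periodic real form $U_0$ with $\widetilde T=T+dd^cU_0$. Choose a smooth function $0\le w\le1$ with compact support in $D$, and set
\[
U:=m^{-2}w^2U_0^{(m)},\qquad\Phi:=w^2(\widetilde B-B)^{(m)}.
\]
Then
\begin{align*}
T+dd^cU&=(1-w^2)T+w^2\widetilde T^{(m)}+O(1/m),\\
B+\Phi&=(1-w^2)B+w^2\widetilde B^{(m)}.
\end{align*}
Together with Proposition \ref{Elementary}, this shows that $(U,\Phi)$ is an $\epsilon$-perturbation for all large $m$.

Apply Lemma \ref{Insertion}, let $m\to\infty$, and then let the set $\{w=1\}$ exhaust $D$. The pairs involved stay in a compact set, on which $v_\epsilon$ is a decreasing limit of continuous functions. We obtain
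\[
v_{2\epsilon}(T,B)\le\av v_\epsilon(\widetilde T+\epsilon T^0,\widetilde B)\le\av v_0(\widetilde T,\widetilde B)+\epsilon N .
\]
The second inequality holds because an $\epsilon$-perturbation of a pair remains one after $\epsilon T^0$ is added to the pair, while $\ell$ grows by at most $\epsilon N$. Now let $\epsilon\to0$.
\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\tau=\frac12N^{-c_2/2}$. By Proposition \ref{Submean}, the function $(T,B)\mapsto4\tau\,v_0(T,\tau B)$ is submean, and it is at most $f$. Theorem \ref{Amplification} gives
\[
v_0(T^0,\tau B^0)\le\frac{N^{1-c_2}}{4\tau}=\tau N .
\]
For small $\epsilon>0$, we can therefore choose an $\epsilon$-perturbation $(U,\Phi)$ of $(T^0,\tau B^0)$ for which the average of $\ell$ is at most $(\tau+\epsilon)N$.

Let $0\le\psi\le1$ be continuous with compact support in $D$. We take it equal to $1$ on the support of $U$ and on all but a fraction $\epsilon$ of $D$. Define
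\[
T':=(1+\epsilon)T^0+dd^cU,\qquad\Psi:=\psi\sum_I\min(1,\tau+\Phi_I)\,\sigma_I .
\]
The average of $\sum_IT'_I$ is $(1+\epsilon)N$ by Stokes' theorem, and $\Psi\le\tau B^0+\Phi$. It follows that
\begin{equation}\label{Model}
0\le\Psi\le B^0,\qquad\int_Z\Psi\le(\tau+\epsilon)\vol(Z),\qquad\av_D\frac{T'\wedge\Psi}{\sigma_{[n]}}\ge\big(1-\tau-O(\epsilon)\big)N,
\end{equation}
for all analytic subsets $Z\subseteq D$ of pure dimension $p$.

At each point of $X$, choose holomorphic coordinates in which $\omega=\beta$ at that point. We move $U$ and $\Psi$ to small coordinate balls centered there. If the radius is small enough, then on the ball the form
\[
(1+\epsilon)\frac{\omega^q}{q!}+dd^cU
\]
is in the interior of the strongly positive cone, and
\[
(1-\epsilon)\beta^k\le\omega^k\le(1+\epsilon)\beta^k\quad\text{for $1\le k\le n$}.
\]
By Vitali's theorem, finitely many disjoint balls of this kind cover all but a fraction $\epsilon$ of the volume of $X$. Let $U_j$ and $\Psi_j$ be the corresponding forms, extended by zero, and set
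\[
\mathscr T:=\omega^q+\frac{q!}{1+\epsilon}\sum_jdd^cU_j,\qquad\Gamma:=(1-\epsilon)\,p!\sum_j\Psi_j .
\]
The form $\mathscr T$ is smooth, closed, strongly positive, nowhere vanishing, and cohomologous to $\omega^q$. Since $p!\,q!\,N\sigma_{[n]}=\beta^n$, the estimates \eqref{Model} give
\[
0\le\Gamma\le\omega^p,\qquad\int_Z\Gamma\le\big(\tau+O(\epsilon)\big)\int_Z\omega^p,\qquad\langle\mathscr T,\Gamma\rangle\ge\big(1-\tau-O(\epsilon)\big)\|\mathscr T\|,
\]
uniformly over all $p$-dimensional subvarieties $Z\subseteq X$.

Let $\mathscr S$ be a weak limit of effective $p$-cycles. These cycles have bounded mass, so they also converge on the continuous form $\Gamma$. Thus $\langle\mathscr S,\Gamma\rangle\le(\tau+O(\epsilon))\|\mathscr S\|$. The form $2\Gamma-\omega^p$ lies between $-\omega^p$ and $\omega^p$, and hence
\[
\|\mathscr T-\mathscr S\|\ge\langle\mathscr T-\mathscr S,\ 2\Gamma-\omega^p\rangle\ge\big(1-2\tau-O(\epsilon)\big)\big(\|\mathscr T\|+\|\mathscr S\|\big).
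\]
Since $2\tau=N^{-c_2/2}<N^{-c}$, the theorem follows by taking $\epsilon$ small enough.
\end{proof}

\end{document}
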